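\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\title[Efimov's Theorem in a Sector]{Efimov's Theorem in a Sector: A Local Obstruction at Infinity to the Isometric Immersion of Negatively Curved Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Efimov's theorems rule out isometric immersions of complete negatively curved surfaces into $\R^3$ under assumptions on the Gauss curvature $K$ in all directions at infinity. We show that the obstruction is present in every sector. If $|K|^{-1/2}$ is comparable to a Lipschitz function in a geodesic sector of a Cartan--Hadamard surface, then that sector has no $C^2$ isometric immersion into $\R^3$, however small its angle. No derivative of $K$ is assumed bounded. This extends Efimov's theorem on the hyperbolic half-plane to all pinched negative curvatures, and to curvatures comparable to $-r^{-p}$ in the optimal range $p\le2$.

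The result follows from a weighted estimate, valid on arbitrary domains under a one-sided curvature bound: the total curvature of an immersed domain is exponentially concentrated near its boundary. The proof is self-contained and also yields Efimov's theorems for complete smooth metrics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns obstructions to $C^2$ isometric immersions of negatively curved surfaces into $\R^3$. Throughout, $(\M,g)$ is a Cartan--Hadamard surface, that is, a smooth complete simply connected surface with Gauss curvature $K\le0$.

Hilbert \cite{Hi} showed that the hyperbolic plane cannot be immersed. The basic results for variable curvature are due to Efimov; see \cite{KM} for an exposition.

\smallskip\noindent
{\bf Theorem A \cite{E64,E66,E68}.} {\it If $K\le-1$, or if $K<0$ and $|K|^{-1/2}$ is Lipschitz, then $(\M,g)$ has no $C^2$ isometric immersion into $\R^3$.}
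\smallskip

Yau \cite{Y} asked for sufficient conditions for existence and suggested decay of the curvature. Hong \cite{Ho} constructed smooth immersions when $r^{2+\gamma}|K|$ is eventually decreasing for some $\gamma>0$, where $r$ is the distance from a point, under bounds on angular derivatives of $\log|K|$. Cao, Han, Huang and Wang \cite{CHHW} reached finite total curvature and allowed controlled oscillations.

All these results, positive and negative, prescribe the behavior of $K$ in every direction. They leave open whether slow decay in a narrow range of directions already prevents an immersion. G\'alvez, Mart\'inez and Teruel \cite{GMT} and Mendon\c ca \cite{Me} extended Efimov's method to surfaces with \emph{compact} boundary. With a noncompact boundary the situation changes: a horodisc covers a pseudosphere, and many unbounded domains of variable curvature can be immersed \cite{T}. For constant curvature, Efimov \cite{E75} proved that a half-plane cannot be immersed, and Vorob'eva \cite{V} treated the class $C^2$. Those arguments use the net of asymptotic curves. For variable curvature the equations of this net involve derivatives of $K$, which leads to slow variation hypotheses of the kind used in \cite{E66}. To the best of our knowledge, no half-plane theorem was known for curvature that is merely pinched.

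\subsection{The main results}
A \emph{sector} is a closed convex region of $\M$ bounded by two geodesic rays with a common origin and an angle in $(0,\pi]$. A sector of angle $\pi$ is a \emph{half-plane}.

\begin{theorem}\label{t:sector}
Let $\mathcal S$ be a sector in a Cartan--Hadamard surface. Assume that there are a positive function $\kappa$ on $\mathcal S$ and a constant $b$ such that
\begin{equation}\label{e:hyp}
1/\kappa\ \text{ is Lipschitz},\qquad \kappa^2\le -K\le b\kappa^2\quad\text{on }\mathcal S.
\end{equation}
Then the interior of $\mathcal S$ has no $C^2$ isometric immersion into $\R^3$.
\end{theorem}

We deduce this from an estimate that requires no upper bound on $|K|$ and no condition on the boundary.

\begin{theorem}\label{t:decay}
Let $\kappa$ be a positive function on $\M$ such that $1/\kappa$ is $L$-Lipschitz, and let $d$ be the distance of the metric $\kappa^2g$. Let $\D\subset\M$ be an open set on which $K\le-\kappa^2$, and put $\delta=d(\cdot,\M\setminus\D)$. If $\D$ has a $C^2$ isometric immersion into $\R^3$, then
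\begin{equation}\label{e:decay}
\int_{\{\delta>C\}}e^{-c\varphi}|K|\,dA_g\le C\int_{\{1\le\delta\le C\}}e^{-c\varphi}|K|\,dA_g
\end{equation}
for every function $\varphi$ that is $1$-Lipschitz with respect to $d$. The constants $c,C>0$ depend only on $L$.
\end{theorem}

Some comments on these statements are in order.

First, \eqref{e:hyp} holds if $K$ lies between two negative constants. It also holds if $|K|^{-1/2}$ is Lipschitz with any constant, and if
\[
a^{-1}(1+r)^{-p}\le-K\le a(1+r)^{-p}\quad\text{on }\mathcal S,\qquad -\infty<p\le2.
\]
The range of $p$ is optimal. For $p>2$, Hong's theorem immerses the whole rotationally symmetric plane with $K=-(1+r^2)^{-p/2}$.

Second, the left side of \eqref{e:decay} is not assumed finite. If $\D=\M$, then $\delta\equiv\infty$ and the right side vanishes, which gives Theorem A. If $\M\setminus\D$ is compact, then $\varphi=0$ gives finite total curvature, as in \cite{GMT,Me}. The choice $\varphi=-\delta$ expresses exponential decay of the curvature measure away from the boundary. The pseudosphere shows that no faster type of decay holds in general.

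Lastly, we do not know whether every half-plane with $K\le-1$ fails to be immersible, with no lower bound on $K$ at all. Theorem \ref{t:decay} gives this whenever the total curvature of each collar of fixed width grows subexponentially along the boundary; see the end of Section \ref{s:global}.

\subsection{Strategy and novelties of the proof}
Following Efimov \cite{E64}, we regard the surface as spread over $S^2$ by its Gauss map. He proved that, in the complete case, this spherical domain has no concave boundary point. The curves in Section \ref{s:local} play the role of his chains, and sweeping by convex obstacles is also his idea.

Our first step is a quantitative form of his lemma, with a short proof, that is uniform over arbitrarily thin triangles. It shows that regions of the sphere can be filled in while moving only a bounded distance on the surface.

The second step replaces the global convexity of the spherical image, which fails in the presence of a noncompact boundary. Far from the boundary, the spherical image near a point is thin along a great circle. If two such circles are too far apart, the corresponding curves must cross on the surface. This singles out one great circle, and each dyadic band around it comes from a bounded part of the surface. Hence moving a distance $r$ on the surface requires crossing about $r$ dyadic bands, which gives the exponential weight in \eqref{e:decay}.

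\subsection{Organization of the paper}
Section \ref{s:prelim} contains notation and a lemma on planar maps. Section \ref{s:local} proves the local estimate, and Section \ref{s:gauss} applies it to the Gauss map. Section \ref{s:thin} studies thin spherical images. Both theorems are proved in Section \ref{s:global}.

\section{Preliminaries}\label{s:prelim}

Until the proof of Theorem \ref{t:sector}, we work under the assumptions of Theorem \ref{t:decay}, and $f$ denotes the immersion. The letters $c,C$ denote positive constants that may change from line to line. They depend only on $L$ and on parameters named in the statement at hand.

\subsection{The conformal distance}
Unless $g$ is mentioned, distances, diameters and balls $B(z,r)$ in $\M$ refer to $d$. We write $N_r(A)$ for the $r$-neighborhood of $A$. Since $1/\kappa$ grows at most linearly, closed balls are compact. Moreover,
\begin{equation}\label{e:kappa}
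\tfrac23\kappa(z)\le\kappa\le2\kappa(z)\quad\text{on the $g$-ball about $z$ of radius }\frac1{2(1+L)\kappa(z)}.
\end{equation}
This $g$-ball lies in $B(z,1)$, and its area is at least the Euclidean one. Placing disjoint unit balls at distances $0,2,4,\dots$ from $z$, we get
\begin{equation}\label{e:area}
\int_{B(z,r)}|K|\,dA_g\ge cr\qquad\text{for }1\le r\le\delta(z).
\end{equation}

\subsection{Sections and charts}
Gauss's theorem holds for $C^2$ isometric immersions \cite{HW}. Thus the Gauss map $\nu:\D\to S^2$ is a $C^1$ local diffeomorphism, and it pulls back the spherical area to $|K|\,dA_g$. A set or path \emph{lies over} $Z\subset S^2$ if its image under $\nu$ lies in $Z$. A \emph{section} over $Z$ is a continuous map $s:Z\to\D$ with $\nu\circ s=\mathrm{id}$; we often identify it with its image. We use three standard facts about local homeomorphisms.
\begin{itemize}
\item[(S1)] Two sections over a connected set that agree at one point coincide.
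\item[(S2)] A section over a compact set extends to a neighborhood.
\item[(S3)] A section over $Z$ with relatively compact image in $\D$ has a limit at each point of $\overline Z$ that has arbitrarily small neighborhoods meeting $Z$ in a connected set.
\end{itemize}
For (S3), note that the cluster set is a connected subset of a discrete fiber.

A \emph{cap} is a round disc in $S^2$. A \emph{chart} is the central projection of an open hemisphere, so great circles become lines. After a rotation, write $\nu=(x,1)/\sqrt{1+|x|^2}$ and $f=(y,y_3)$ with $x,y\in\R^2$. Along a section we have $x\cdot dy+dy_3=0$. Hence $u=x\cdot y+y_3$ is a $C^2$ function of $x$, and
\[
y=\nabla u,\qquad g=|dy|^2+(x\cdot dy)^2,\qquad \det D^2u=\frac1{K(1+|x|^2)^2}.
\]
In particular,
\begin{equation}\label{e:MA}
|dy|^2\le g\le(1+|x|^2)|dy|^2,\qquad -\kappa^{-2}\le\det D^2u<0.
\end{equation}

\subsection{Combining two paths}
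The next lemma is a continuous version of the familiar fact that edge distance in a CAT(0) square complex counts separating hyperplanes.

\begin{lemma}\label{l:two}
Let $D\subset\R^2$ be a simply connected domain and $(p_1,p_2):D\to\R^2$ a $C^1$ local diffeomorphism. Let $\alpha_1,\alpha_2$ be piecewise $C^1$ paths in $D$ with the same endpoints. Then
\[
\inf_\alpha\int_\alpha\big(|dp_1|+|dp_2|\big)\le\int_{\alpha_1}|dp_1|+\int_{\alpha_2}|dp_2|,
\]
where $\alpha$ ranges over the paths in $D$ with these endpoints.
\end{lemma}

\begin{proof}
A \emph{leaf} of $p_1$ is a component of a level set. Since $p_2$ is strictly monotone along it, a leaf is a properly embedded line, and it separates $D$ into two parts. The same holds for leaves of $p_2$. Among paths made of finitely many arcs of leaves, choose $\alpha$ whose length $\int(|dp_1|+|dp_2|)$ is within $\eps$ of the infimum. Let $\mu=|d(p_1\circ\alpha)|$.

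Discard the finitely many values of $p_1$ at the vertices and endpoints of $\alpha$. All other levels are crossed transversally. Call such a crossing \emph{repeated} if $\alpha$ crosses the same leaf at another time. If $t<t'$ are crossings of one leaf, replacing $\alpha|_{[t,t']}$ by an arc of that leaf shortens $\alpha$ by at least $\mu([t,t'])$. This can be done simultaneously on finitely many disjoint intervals $(t,t')$, so their total measure is at most $\eps$.

Nearby leaves are also crossed twice, so these open intervals cover the repeated crossings. Any finite family of intervals has a subfamily with the same union that splits into two disjoint families. Thus the repeated crossings have $\mu$-measure at most $2\eps$.

A leaf crossed exactly once separates the endpoints, so $\alpha_1$ meets it. Integrating the number of crossings over the values of $p_1$ gives $\int_\alpha|dp_1|\le\int_{\alpha_1}|dp_1|+2\eps$. The same argument applies to $p_2$.
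\end{proof}

\section{The Local Estimate}\label{s:local}

Each triangle below has a distinguished side, its \emph{base}. The other two are its \emph{slanted sides}. The constants in the next proposition do not depend on the shape of the triangle.

\begin{proposition}\label{p:local}
For each $A>0$ there are $C_0,\omega_0>0$ with the following property. Let $T\subset\{|x|\le A\}$ be a triangle in a chart, with diameter $\omega\le\omega_0$ and centroid $x_0$. Let $s$ be a section over a simply connected domain $D$ with $x_0\in D\subset\inte T$. Put $z=s(x_0)$ and $r=C_0\omega/\kappa(z)$. Then the component $U$ of $\{x\in D:\dist_g(s(x),z)<r\}$ containing $x_0$ has a limit point on $\partial D$ outside the base. Moreover, $s(U)\subset B(z,2C_0\omega)$.
\end{proposition}

\begin{proof}
We fix $C_0$ at the end, and then take $\omega_0$ so small that \eqref{e:kappa} holds on the $g$-ball of radius $2r$ about $z$. This gives the last assertion. Suppose that $\overline U\cap\partial D$ lies in the base.

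Choose affine coordinates $x=x_*+E\zeta$ in which the base has endpoints $(\pm1,0)$ and the apex is $(0,3)$. Then $x_0$ is $(0,1)$ and $\|E\|\le\omega$. Put $\Delta=|\det E|$, $\hat y=E^Ty=\nabla_\zeta u$ and $W=D_\zeta^2u$. By \eqref{e:MA},
\[
-\rho^2\le\det W<0\ \text{ on }U,\quad\text{where }\rho=\frac{2\Delta}{\kappa(z)},\qquad\text{and}\quad \operatorname{Area}_g s(U)\le\frac{C\Delta}{\kappa(z)^2}.
\]

{\it Step 1. We find short level curves.}
The set $U'=U\cap\{\zeta_2\ge1/4\}$ has compact closure in $D$. Near this closure, mollify $\dist_g(s(\cdot),z)$ to a smooth function $\psi$ that differs from it by less than $r/10$ and has $|\nabla\psi|_g\le2$. By the coarea formula and Sard's theorem, there is $t\in(r/3,2r/3)$ such that $\{\psi=t\}\cap U'$ has $g$-length
\begin{equation}\label{e:short}
l\le\frac{C\Delta}{\kappa(z)^2r}
\end{equation}
and consists of finitely many disjoint smooth circles and arcs, the arcs ending transversally on $\{\zeta_2=1/4\}$. Each of these curves cuts a bounded region, its \emph{inside}, from the half-plane $\{\zeta_2>1/4\}$.

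Let $V$ be the component of $U\cap\{\psi<t,\ \zeta_2>1/4\}$ containing $x_0$. Exactly one of the curves on $\partial V$ has $V$ inside it, namely the one through a highest point of $\overline V$. Call it $\Gamma$.

{\it Step 2. We join $x_0$ to $\Gamma$ in two ways.}
Set
\[
\xi_\pm=\zeta_2\pm\tfrac12\zeta_1,\qquad e_\pm=(1,\mp\tfrac12),\qquad e_2=(0,1),\qquad p_\pm=e_\pm\cdot\hat y .
\]
A vector $X=e_2+ae_\pm$ satisfies $d\xi_\pm(X)=1$ and $dp_\pm(X)=W(e_\pm,e_2)+aW(e_\pm,e_\pm)$. If $W(e_\pm,e_\pm)\ne0$, the last expression vanishes for some $a$. Otherwise its square equals $-\det W\le\rho^2$. A partition of unity therefore gives smooth vector fields $X_\pm$ on $U$ with
\[
d\xi_\pm(X_\pm)=1,\qquad |dp_\pm(X_\pm)|<2\rho .
\]

Fix a sign and follow $X_\pm$ from $x_0$ to $\partial V$. The line $\zeta_2=1/4$ is not reached, since $\xi_\pm\le3/4$ on its intersection with $T$, while $\xi_\pm(x_0)=1$. If we meet a curve $\Gamma'\ne\Gamma$, we move along $\Gamma'$ to a maximum point of $\xi_\pm|_{\Gamma'}$. There $X_\pm$ points away from the inside of $\Gamma'$, hence into $V$. We resume following $X_\pm$ and never meet $\Gamma'$ again.

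Since $\xi_\pm\le3$ on $T$, we reach $\Gamma$ after a total flow time of at most $2$. Prolong one of the two paths along $\Gamma$ so that they have a common endpoint $x_1$. The resulting paths $\alpha_\pm$ satisfy
\[
\int_{\alpha_\pm}|dp_\pm|\le4\rho+C\omega l .
\]

{\it Step 3. We reach a contradiction.}
By Lemma \ref{l:two}, some path in $D$ from $x_0$ to $x_1$ has $\int|d\hat y|\le C(\rho+\omega l)$. Since $\|E^{-1}\|=\|E\|/\Delta$, it follows from \eqref{e:MA} and \eqref{e:short} that
\[
\frac r5\le\dist_g(z,s(x_1))\le\frac{C\omega}{\Delta}(\rho+\omega l)\le\frac{C\omega}{\kappa(z)}\Big(1+\frac1{C_0}\Big).
\]
Here $C$ is independent of $C_0$, so this is false for large $C_0$.
\end{proof}

\section{Properties of the Gauss Map}\label{s:gauss}

From now on, each statement assumes that $\delta>C$ on the given subsets of $\M$. Every set built in a proof lies within a bounded distance of the given ones. We always take $C$ large enough for the earlier statements to apply to these sets.

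In a chart, take affine coordinates $x=x_*+E\zeta$ with $\|E\|\le1$, and put $O_\tau=\{|\zeta|\le\tau\}$. Let $\gamma$ be a simple polygonal arc, or a simple closed polygon, that begins and ends in $\inte O_\tau$. An \emph{excursion} at radius $\tau$ is the closure $e$ of a component of $\gamma\setminus O_\tau$. Together with an arc of $\partial O_\tau$, it bounds a closed disc $H(e)$ outside $\inte O_\tau$. This disc lies in the convex hull of $e$.

We assume that the local minima of $|\zeta|$ along $\gamma\setminus\inte O_\tau$ have distinct values. In each application, a small perturbation achieves this.

\begin{lemma}\label{l:fill}
Let $\gamma\subset\{|x|\le A,\ |\zeta|\le A\}$ be as above at a radius $\tau_0>0$. Let $\tilde\gamma$ be a lift of $\gamma$, not necessarily closed, on which $\delta>C$. Then the lift of each excursion $e$ extends to a section over $H(e)$ with values in $N_C(\tilde\gamma)$. Here $C$ depends only on $A$ and $L$.
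\end{lemma}

\begin{proof}
We decrease $\tau$ from $A$ to $\tau_0$, and show that the sections exist at every radius.

{\it Step 1. Existence at $\tau$ implies existence at slightly smaller radii.}
A component of $\gamma\cap\{|\zeta|\ge\tau\}$ is a vertex, an excursion, or two excursions $e_1,e_2$ with a common endpoint. In the last case, $H(e_1)$ and $H(e_2)$ are nested or meet only at that endpoint. By (S1), their sections agree on the intersection. So in each case we have a section over the union of the component and its discs, and by (S2) over a neighborhood of this union. For $\tau'<\tau$ close to $\tau$, this neighborhood contains the disc of the corresponding excursion at radius $\tau'$.

{\it Step 2. Existence at all larger radii implies existence at $\tau$, with the bound.}
Let $e$ be an excursion at radius $\tau$. The sections at slightly larger radii give a section $s$ over $H(e)\setminus O_\tau$. Let $\zeta_0\in\inte H(e)$, and put $t=|\zeta|^2-\tau^2$ and $t_0=t(\zeta_0)$. In orthonormal coordinates $(a,v)$ centered at $\zeta_0$, with $v$ radial,
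\[
t=t_0+2|\zeta_0|v+a^2+v^2 .
\]
For a small constant $\sigma$, put $\beta=\sigma t_0/|\zeta_0|$. Let $T$ be the triangle with base endpoints $(\pm3\sqrt{\sigma t_0},-\beta)$ and apex $(0,2\beta)$. Its centroid is $\zeta_0$, its diameter in the chart is at most $6\sqrt{\sigma t_0}$, and $t\ge(1-2\sigma)t_0>0$ on $T$. On the slanted sides, parametrized by $q\in[0,1]$,
\[
t\ge t_0+\sigma t_0(4-6q+9q^2)\ge(1+3\sigma)t_0 .
\]

Since $t_0\le A^2$, we can fix $\sigma$ so that Proposition \ref{p:local} applies. Take for $D$ the component of $\inte T\cap\inte H(e)$ containing $\zeta_0$, which is simply connected. We get $\zeta_1\in H(e)$ with $d(s(\zeta_0),s(\zeta_1))\le C\sqrt{t_0}$, such that either $\zeta_1\in e$ or $t(\zeta_1)\ge(1+3\sigma)t_0$.

Repeat this until $e$ is reached. The values of $t$ increase geometrically and are at most $A^2$, so the total distance is at most $C$. Thus $s$ has relatively compact image in $\D$, and it extends to $H(e)$ by (S3).
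\end{proof}

\begin{lemma}\label{l:gauss}
Let $Q$ be an open cap of radius at most $\varrho<\pi/2$, viewed in the chart at its center. Let $A$ be a connected open set over $Q$ on which $\delta>C$. The following hold, with $C$ depending on $\varrho$.
\begin{itemize}
\item[(a)] $\nu$ is injective on $A$. Any lift to $A$ of a simple closed polygon is closed, and it extends to a section over the enclosed region, with values within distance $C$ of the lift.
\item[(b)] Two points of $A$ over a concentric open cap $Q'$ are joined by a path in $N_C(A)$ over $Q'$.
\item[(c)] Let $P$ be the convex hull of $\nu(A)$. There is $o\in P$ such that each point of $o+0.9(P-o)$ is the image of a point joined to $A$ by a path in $N_C(A)$ over $P$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Consider a lift of a simple closed polygon, and apply Lemma \ref{l:fill} with discs shrinking to the initial point. This gives a section over the enclosed region minus that point, within distance $C$ of the lift. By (S3) it has a limit at the initial point. Hence the lift is closed.

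Suppose that $\nu$ is not injective. Among polygonal paths in general position in $A$ whose endpoints are distinct and have the same image, choose one whose image has the fewest self-intersections. At any further self-intersection, we could either delete a loop or pass to a subpath of the same kind. So the image is a simple closed polygon, a contradiction.

(b) By (a), the two points are joined by the lift of a simple polygonal arc. Apply Lemma \ref{l:fill} with a disc slightly smaller than $Q'$. Replace each excursion $e$ by the lift of the circular arc in $\partial H(e)$.

(c) By John's theorem on inscribed ellipses, there are affine coordinates with $\|E\|=1$ in which $P$ contains an open disc of radius $a\le C$ about a point $o$, and lies in the concentric disc of radius $2a$. Since $\nu(A)$ is open and connected, it contains a simple polygonal arc $\gamma$ whose convex hull $P'$ contains $o+0.95(P-o)$.

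Let $p\in o+0.9(P-o)$ with $p\notin\gamma$. Its distance from $\partial P'$ is at least $a/20$. For each oriented edge $I_i$ of $P'$, let $\gamma_i$ be the subarc of $\gamma$ with the same endpoints. As chains, $\sum\gamma_i=0$ and $\sum I_i=\partial P'$. So some closed curve $\gamma_i-I_i$ has nonzero winding number about $p$.

Choose a closed disc of radius $1000a$ that contains $I_i$ in its interior and does not contain $p$. Outside this disc, the winding number is a signed sum of the indicator functions of the discs $H(e)$ of $\gamma_i$. Hence $p\in H(e)\subset P$ for some excursion $e$, and Lemma \ref{l:fill} applies.
\end{proof}

By passing to small neighborhoods, (a) and (b) also apply to path-connected sets that are not open.

\begin{lemma}\label{l:exit}
There is $\lambda\in(0,10^{-3}]$ with the following property. Let $\delta(z)>C$, and let $T$ be a triangle of diameter at most $\lambda$ with centroid $\nu(z)$, in a chart centered within distance $1$ of $\nu(z)$. Then a path in $B(z,1)$ over $T$ joins $z$ to a point over a slanted side.
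\end{lemma}

\begin{proof}
Take $r$ as in Proposition \ref{p:local}, and let $G$ be the open $g$-ball of radius $2r$ about $z$. For small $\lambda$, we have $G\subset B(z,1)$. Let $A$ be the component of $G\cap\nu^{-1}(\inte T)$ containing $z$. By Lemma \ref{l:gauss}(a), $A$ is a section over $D=\nu(A)$, and each simple closed polygon in $D$ bounds a section. The latter is an embedded disc in $\M$ with boundary in $G$, so it lies in $G$. Thus $D$ is simply connected.

By Proposition \ref{p:local}, $A$ has a limit point $z'$ with $\dist_g(z,z')\le r$ and with $\nu(z')\in\partial D$ outside the base. If $\nu(z')\in\inte T$, then $z'\in A$, which is impossible. So $\nu(z')$ lies on a slanted side. A short lifted segment joins $z'$ to $A$.
\end{proof}

We fix this $\lambda$ for the rest of the paper.

\section{Thin Spherical Images}\label{s:thin}

Let $Q(z,a)$ be the open cap of radius $a$ about $\nu(z)$. Let $A_r(z)$ be the component of $B(z,r)\cap\nu^{-1}(Q(z,\lambda))$ containing $z$. For a great circle $\ell$, the \emph{height} $|z|_\ell$ is the spherical distance from $\nu(z)$ to $\ell$. Longitudes, meridians and parallels refer to $\ell$ as the equator. Put
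\[
w_r(z)=\sup_{A_r(z)}|\cdot|_\ell .
\]

\begin{lemma}\label{l:long}
There are $R,C_1\ge1$ and $\eps_0>0$ such that the following holds. If $\delta(z)>C$ and $w_R(z)\le\eps\le\eps_0$, then there is a path $\Gamma\subset B(z,R)$ of height at most $C_1\eps$ through points $z_k$, $|k|\le N$, where $z_0=z$ and $N=\lceil40/\lambda\rceil$. The part of $\Gamma$ between two consecutive points lies over the cap of radius $\lambda$ about one of their images. Their longitudes $\theta_k$, measured continuously along $\Gamma$, satisfy $\theta_0=0$ and $\lambda/4\le\theta_{k+1}-\theta_k\le\lambda$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{e:prop}
w_r(z')\le Cw_{r+C}(z)\qquad\text{if }z'\in A_1(z),\ r\ge1,\ \delta(z)>r+C.
\end{equation}
The connected set $A=A_1(z)\cup A_r(z')$ lies over $Q(z,2\lambda)$. In the chart centered at $\nu(z)$, the height is comparable to $|a(x)|$ for an affine function $a$. Let $p\in\nu(A)$, and take $o$ from Lemma \ref{l:gauss}(c). The points $q_0=0.1\,o$ and $q_1=0.1\,o+0.09\,p$ lie in $o+0.9(P-o)$ and in $Q(z,\lambda)$. By Lemma \ref{l:gauss}(c) and (b), they belong to $\nu(A_{r+C}(z))$. Since $a(p)=a(0)+(a(q_1)-a(q_0))/0.09$, we obtain \eqref{e:prop}.

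Suppose that $z_k$ has been chosen and $w_1(z_k)\le\lambda/1000$. Apply Lemma \ref{l:exit} to an isosceles triangle with base of length $\lambda/2$ and apex at distance $\lambda/2$ from $\nu(z_k)$, in the direction of increasing longitude. The resulting path lies in $A_1(z_k)$, so it can meet a slanted side only near the apex. Let $z_{k+1}$ be its endpoint. Proceed likewise in the opposite direction. Applying \eqref{e:prop} at most $N$ times determines $R$, $C_1$ and $\eps_0$.
\end{proof}

We say that $z$ is \emph{$\eps$-thin along $\ell$} if $w_R(z)\le\eps$. A subset of $\M$ is \emph{small} if it is covered by at most $C$ balls of radius $C$, with $C$ depending only on $L$. A connected small set has bounded diameter. Fix
\[
\Lambda=1000C_1,\qquad \eta=\min\Big\{\eps_0,\frac1{2\Lambda}\Big\},\qquad \eps_*=\min\Big\{\eps_0,\frac{\lambda}{100\Lambda}\Big\}.
\]

Let $z$ be $\eps$-thin along $\ell$. A point $m$ is \emph{attached} to $z$ if it is reached from $z$ by a path in $\{\delta>C\}$ of the following form: a piece over $Q(z,10\lambda)$, followed by a lift of at most one full turn of a parallel. A point is \emph{$h$-exceptional} if it is $\eta h$-thin along a great circle that makes an angle less than $h/2$ with $\ell$. Two facts follow from the definitions:
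\begin{itemize}
\item[(E1)] An $h$-exceptional point has height less than $h$.
\item[(E2)] A $\Lambda\eps$-exceptional point is $\eps/2$-thin along a great circle at an angle less than $\Lambda\eps/2$ from $\ell$.
\end{itemize}

\begin{proposition}\label{p:pack}
Let $z$ be $\eps$-thin along $\ell$, with $\eps\le\eps_*$, and let $h\ge\Lambda\eps$. The points of height at most $2h$ that are attached to $z$ and are not $h$-exceptional form a small set.
\end{proposition}

\begin{proof}
Attached points have height at most $11\lambda$, so we may assume $h\le11\lambda$. Let $\Gamma$ and $z_k$ be given by Lemma \ref{l:long}; then $\Gamma$ has height at most $h/1000$. Let $m$ be a point of the set in question. We may assume $d(m,z)>2R$, so that
\begin{equation}\label{e:miss}
B(m,R)\cap\Gamma=\emptyset .
\end{equation}

{\it Step 1. We join $m$ to some $z_k$ with $|\theta_k|\le2\pi$ by a path over $Q(z_k,20\lambda)$.}
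Let $m_0$ be the initial point of the lifted parallel. Let $m_k$ be its point whose longitude differs from that of $m_0$ by $\theta_k$. Then $m_k$ lies over $Q(z_k,11\lambda)$. If $m_k$ is joined to $z_k$ over $Q(z_k,20\lambda)$, then $m_{k\pm1}$ is joined to $z_{k\pm1}$ over $Q(z_{k\pm1},22\lambda)$. By Lemma \ref{l:gauss}(b), the radius can be reduced to $20\lambda$. At most $N$ such steps are needed, so the final path stays within a bounded distance of $\Gamma$ and of the path attaching $m$.

{\it Step 2. The point $m$ is not $\eta h$-thin along any great circle $\ell'$.}
Otherwise $\ell'$ makes an angle at least $h/2$ with $\ell$. Lemma \ref{l:long} gives a path $\Gamma'\subset B(m,R)$ whose image stays within $h/1000$ of $\ell'$. Let $q$ be the point of $\ell\cap\ell'$ nearest to $\nu(z_k)$.

Follow $\Gamma$ from $z_k$, and $\Gamma'$ from $m$, far enough to cover a length $1/10$ on both sides of $q$. At distance $1/20$ from $q$, the circle $\ell$ is more than $h/100$ away from $\ell'$. So the image of $\Gamma$ crosses the strip containing the image of $\Gamma'$, and the two images intersect.

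These two subpaths and the path from Step 1 form a connected set over a cap of radius $1$. By Lemma \ref{l:gauss}(a), $\Gamma$ and $\Gamma'$ intersect in $\M$. This contradicts \eqref{e:miss}.

{\it Step 3. There is a connected open set $A\subset A_R(m)$ containing $m$, of height at most $Ch$, whose image has a convex hull of area at least $ch$.}
Suppose first that $A_R(m)$ has height less than $1000h$. The hull of its image has width at least $\eta h$ by Step 2, and diameter at least $c$ by Lemma \ref{l:exit}. So we take $A=A_R(m)$.

Otherwise $998h\le\lambda$. Take a path in $A_R(m)$ from $m$ to a first point of height $1000h$, with image $p$. Use the chart centered at the point of $\ell$ nearest to $\nu(m)$, arranged so that $\ell=\{x_2=0\}$, $\nu(m)=(0,v)$ and $p_2>0$. Then
\[
|v|\le2.1h,\qquad p_2-v\ge980h,\qquad |p_1|\le2\lambda .
\]
Apply Lemma \ref{l:exit} to the triangle with base endpoints $(\pm\lambda/4,v+4h)$ and apex $(0,v-8h)$. We get a path in $A_R(m)$ from $m$ to a point whose image $q$ lies on a slanted side.

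The part of $\Gamma$ with longitudes within about $30\lambda$ of $\theta_k$ covers all longitudes of $Q(m,\lambda)$. By Step 1, Lemma \ref{l:gauss}(a) and \eqref{e:miss}, its image is disjoint from $\nu(A_R(m))$. Since $p$ lies above this image, $q_2\ge-h$. It follows that $|q_1|\ge\lambda/10$ and $|q_2-v|\le4h$. The triangle with vertices $\nu(m),p,q$ therefore has area at least $\lambda h$. We take for $A$ a small neighborhood of the two paths.

{\it Step 4. We count.}
By Lemma \ref{l:gauss}(c), there is a set $F(m)\subset B(m,C_2)$ of height at most $Ch$, whose image has area at least $ch$. Its points are joined to $m$ in $B(m,C_2)$ over $Q(m,\lambda)$.

Consider points $m$ with the same index $k$ and mutual distances greater than $2C_2$. The sets $F(m)$ are disjoint and lie in one connected set over $Q(z_k,40\lambda)$. By Lemma \ref{l:gauss}(a), their images are disjoint. These images lie in a strip of area $Ch$, so there are at most $C$ such points. There are at most $2N+1$ indices $k$, and the proposition follows.
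\end{proof}

\begin{lemma}\label{l:nonthin}
Let $\Omega\subset\{\delta>C\}$ be a path-connected set over a cap of radius $4\lambda$. If no point of $\Omega$ is $\eps_*$-thin along a great circle, then $\Omega$ is small.
\end{lemma}

\begin{proof}
For $m\in\Omega$, the convex hull of $\nu(A_R(m))$ has width at least $\eps_*$, hence area at least $c$. Now argue as in Step 4 above.
\end{proof}

\section{The Global Estimate}\label{s:global}

We first show that a piece of bounded diameter cannot cover a cap of definite size far from the boundary.

\begin{lemma}\label{l:thick}
Let $s$ be a section over a closed cap of radius $\lambda/4$, whose image has diameter at most $C_3$. Let $m$ be its value at the center. Then $\delta(m)\le C$, where $C$ depends only on $C_3$ and $L$.
\end{lemma}

\begin{proof}
We choose large constants $r_1$ and then $r_2$, and suppose that $\delta(m)>r_2+C$.

{\it Step 1. We enlarge sections over caps.}
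There is no section in $\overline B(m,r_2)$ over a closed cap of radius $\pi/2+\lambda$. Indeed, Lemma \ref{l:gauss}(a), applied to a polygon just around the complementary cap, would complete it to a section over $S^2$. Its image would be compact and open in $\M$.

By (S2) and (S3), we obtain the following for $r\le r_2$. Any section in $B(m,r)$ over a closed cap extends to a section in $\overline B(m,r)$ over a concentric closed cap of radius less than $\pi/2+\lambda$, with a boundary point at distance exactly $r$ from $m$.

{\it Step 2. We find a section over almost a hemisphere.}
Extend $s$ in this way with $r=r_1$. Divide the radius leading to that boundary point into boundedly many arcs of length at most $\lambda$. If $r_1$ is large, Lemma \ref{l:nonthin} shows that one of the lifted arcs contains a point $z^0$ that is $\eps_*$-thin along some great circle $\ell_0$.

The enlarged cap contains a cap of radius $\lambda/4$ that contains $\nu(z^0)$. Hence $z^0$ is joined within the section, over $Q(z^0,\lambda)$, to a point of height between $\lambda/4$ and $\lambda$. Lift the parallel through this point. By Proposition \ref{p:pack} and (E1), the lift has bounded diameter as long as it exists, so it makes a full turn.

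Apply Lemma \ref{l:gauss}(a), with $\varrho=\pi/2-\lambda/5$, to a polygon closely circumscribed about this parallel. We obtain a section $S\subset B(m,r_1+C)$ over a cap of radius between $\pi/2-\lambda$ and $\pi/2-\lambda/4$, centered at a pole $a_0$ of $\ell_0$.

{\it Step 3. We enclose a large ball.}
Put $\eps^j=2^{-j}\eps_*$. Suppose that $z^j$ is $\eps^j$-thin along a great circle $\ell_j$, with a pole $a_j$ within $\Lambda(\eps_*-\eps^j)\le\lambda/100$ of $a_0$. Suppose also that $z^j$ is joined to $S$ by a path in $\overline B(m,r_2)$ over $Q(z^j,4\lambda)$. This holds for $j=0$.

Restrict $S$ to the cap of radius $\pi/2-2\lambda$ about $a_j$, and extend it by Step 1, with $r=r_2$, to a section $S_j$. Its boundary $\partial S_j$ lies over a parallel of $\ell_j$ of height at most $2\lambda$. All points of $\partial S_j$ are attached to $z^j$: go first to $S$, then along a meridian in $S\cup S_j$, and then along $\partial S_j$.

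If $\partial S_j$ contains a $\Lambda\eps^j$-exceptional point, call it $z^{j+1}$. By (E2), the assumptions above hold for $j+1$. This cannot continue forever, because the sets $\nu(A_R(z))$, for $z$ in the compact set $\overline B(m,r_2)$, contain caps of a common positive radius.

So for some $j$ there is no such point. Apply Proposition \ref{p:pack} and (E1), taking for $h$ the larger of $\Lambda\eps^j$ and the height of $\partial S_j$. Then $\partial S_j$ has diameter at most $C$, independently of $r_2$. Since it has a point at distance $r_2$ from $m$, it misses $B(m,r_2-C)$. This connected ball meets $S_j$ when $r_2$ is large, so it lies in $S_j$. Its total absolute curvature is therefore at most $4\pi$. For large $r_2$ this contradicts \eqref{e:area}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:decay}]
Cover $S^2$ by boundedly many caps of radius $\lambda$. Let $Q_1$ be one of them, and let $Q_i$ be the concentric open cap of radius $i\lambda$. Let $\Omega$ be a component of $\{\delta>C_4\}\cap\nu^{-1}(Q_4)$, where $C_4$ is large enough for Sections \ref{s:gauss} and \ref{s:thin}. In particular, $\nu$ is injective on $\Omega$.

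{\it Step 1. There is a great circle $\ell$ such that $\Omega\cap\{h\le|\cdot|_\ell\le2h\}$ is small for every $h>0$.}
If $\Omega$ has no $\eps_*$-thin point, any $\ell$ will do, by Lemma \ref{l:nonthin}. Otherwise start with such a point and its circle $\ell_0$. Note that all points of $\Omega$ are attached to any thin point of $\Omega$.

Suppose that a point of $\Omega$ is $\eps^j$-thin along $\ell_j$, where $\eps^j=2^{-j}\eps_*$. By Proposition \ref{p:pack} and (E1), the assertion holds for $\ell_j$ and all $h\ge\Lambda\eps^j$. If $\Omega$ has no $\Lambda\eps^j$-exceptional point, its part of height at most $2\Lambda\eps^j$ is also small, and we take $\ell=\ell_j$. Otherwise (E2) provides $\ell_{j+1}$.

If this process never stops, the circles converge to a great circle $\ell$ at an angle at most $\Lambda\eps^j$ from $\ell_j$. Given $h$, choose $j$ with $\Lambda\eps^j\le h/2$. The band in question then has heights in $[h/2,4h]$ with respect to $\ell_j$, so it is small.

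Consequently, there is $C_5$ such that
\begin{equation}\label{e:band}
\text{every connected subset of $\Omega\cap\{h\le|\cdot|_\ell\le2h\}$ has diameter at most $C_5$.}
\end{equation}

{\it Step 2. There is $C_6>C_4+1$ such that $\delta<C_6$ at all points of $\Omega$ over $Q_3$ of height at least $\lambda$.}
On the cap of radius $\lambda/4$ about the image of such a point, the height varies by a factor less than $2$. If $\delta>C_4+C_5$ at the point, then \eqref{e:band}, (S2) and (S3) give a section over this cap with diameter at most $C_5$. Lemma \ref{l:thick} now applies.

{\it Step 3. We move along meridians.}
Let $z\in\Omega$ lie over $Q_1$, with $\delta(z)>C_6+C_5$ and height $h>0$. By Step 2, $h<\lambda$. Lift the meridian from $\nu(z)$ in the direction away from $\ell$. By \eqref{e:band}, the lift continues as long as $\delta\ge C_6$ and the height is at most $\lambda$. By Step 2, it reaches a first point $z^*$ with $\delta(z^*)=C_6$, at a height $h^*<\lambda$. Again by \eqref{e:band},
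\[
h<h^*/2,\qquad d(z,z^*)\le C_5\big(1+\log_2(h^*/h)\big).
\]
The final part $I$ of this lift, with heights in $[h^*/2,h^*)$, lies within distance $C_5$ of $z^*$. In particular, $I\subset\{C_6<\delta\le C_6+C_5\}$.

Take $c=(\log2)/(2C_5)$. Then $e^{-c\varphi(z)}\le C(h^*/h)^{1/2}e^{-c\varphi(z^*)}$. Integrating in $h$ over all points $z$ with the same $z^*$, we get
\[
\int e^{-c\varphi(z)}\,dh\le Ch^*e^{-c\varphi(z^*)}\le C\int_Ie^{-c\varphi}\,dh .
\]
Different points $z^*$ give disjoint arcs $I$. In longitude and height, $|K|\,dA_g=\cos h\,dh\,d\theta$, and here $\cos h\ge1/2$. Summing over $z^*$ and integrating in $\theta$ yields
\[
\int_{\Omega\cap\nu^{-1}(Q_1)\cap\{\delta>C_6+C_5\}}e^{-c\varphi}|K|\,dA_g\le C\int_{\Omega\cap\{C_6<\delta\le C_6+C_5\}}e^{-c\varphi}|K|\,dA_g .
\]
We sum over the components $\Omega$ and the finitely many caps to obtain \eqref{e:decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sector}]
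Let $L$ be a Lipschitz constant of $1/\kappa$. Constants may now also depend on $b$.

{\it Step 1. The sector contains a half-plane.}
We may assume that its angle is less than $\pi$. Let $o$ be its vertex, and bisect it by a ray. By area comparison, each half has total absolute curvature at least a positive multiple of $\int_0^\infty r(1/\kappa(o)+Lr)^{-2}dr=\infty$.

Consider the geodesic perpendicular to the bisector at $g$-distance $t$ from $o$. If it meets a side of the sector, it cuts off a triangle that contains all points of one half within $g$-distance $t$ of $o$. By the Gauss--Bonnet formula, this triangle has total absolute curvature less than $\pi$. Thus for large $t$ the geodesic meets neither side, and it bounds a half-plane $\Pi\subset\mathcal S$.

{\it Step 2. We construct the weight.}
In geodesic coordinates based on $\partial\Pi$, we have $\Pi=\{t\ge0\}$ and
\[
g=J^2ds^2+dt^2,\qquad J_{tt}=|K|J,\qquad J(s,0)=1,\quad J_t(s,0)=0 .
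\]
Put $\kappa_0(s)=\kappa(s,0)$, and redefine $\kappa(s,t)=\kappa_0(s)$ for $t<0$. Since the projection onto $\Pi$ is $1$-Lipschitz, $1/\kappa$ is $L$-Lipschitz on $\M$. We claim that
\begin{equation}\label{e:J}
\kappa J\ge c_0\kappa_0\quad\text{on }\M
\end{equation}
for some $c_0>0$.

For $t\le t_0=1/(2(1+L)\kappa_0)$, this follows from $J\ge1$ and \eqref{e:kappa}. For $t\ge t_0$, we have $J_t\ge\int_0^{t_0}\kappa^2dt\ge c\kappa_0$. The function $v=J_t/(\kappa J)$ vanishes at $t=0$ and satisfies $v_t\le\kappa(b+Lv-v^2)$ for almost every $t>0$. Hence $v\le L+\sqrt b$, and \eqref{e:J} follows.

Put $\sigma(s)=\int_0^s\kappa_0$, which maps $\R$ onto $\R$. By \eqref{e:J}, the function $\varphi=c_0|\sigma(s)|$ satisfies $|\nabla\varphi|_g\le\kappa$. It is therefore $1$-Lipschitz for $d$.

{\it Step 3. The weighted curvature of a collar is finite.}
Let $\D=\inte\Pi$, and for $n\in\mathbb Z$ let $z_n\in\partial\Pi$ be the point with $\sigma=n$. Each point of $\Pi\cap\{\delta\le C\}$ is joined to some $z_n$ by a path in $\Pi$ of $d$-length at most $C+1$. At such a point, $\varphi\ge c_0|n|-C-1$.

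For each $n$, the set of these points has bounded total absolute curvature. To see this, put $r_0=1/(100(1+L))$, and let $G(z)$ be the intersection of $\Pi$ with the $g$-ball of radius $r_0/\kappa(z)$ about $z\in\Pi$. Since $\Pi$ is convex, the Bishop--Gromov inequalities apply inside it. By \eqref{e:hyp} and \eqref{e:kappa}, $G(z)$ has bounded total absolute curvature, and the concentric set of three times the radius is covered by boundedly many sets $G(z')$. A bounded number of iterations proves the assertion. Thus
\[
\int_{\Pi\cap\{\delta\le C\}}e^{-c\varphi}|K|\,dA_g\le C'\sum_{n\in\mathbb Z}e^{-cc_0|n|}<\infty .
\]

{\it Step 4. We conclude.}
If $\D$ had a $C^2$ isometric immersion, Theorem \ref{t:decay} and Step 3 would give $\int_\Pi e^{-c\varphi}|K|\,dA_g<\infty$. But $\varphi$ is bounded on $\{0\le s\le1\}$, and by \eqref{e:J},
\[
\int_0^1\!\int_0^\infty|K|J\,dt\,ds\ge c_0\int_0^1\kappa_0(s)\int_0^\infty\kappa\,dt\,ds=\infty ,
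\]
because $1/\kappa$ grows at most linearly. This contradiction proves the theorem.
\end{proof}

For a half-plane with $K\le-1$, take $\kappa=1$ and $\varphi=|s|$. Step 4 then rules out an immersion whenever, for each fixed $w$, the total absolute curvature of $\{|s|\le n,\ 0\le t\le w\}$ is $e^{o(n)}$. This is the criterion stated in the introduction.

\end{document}
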